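\documentclass[12pt,reqno,letterpaper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}

\parskip=8pt minus 2pt

\title[Automorphisms of Solvable Galois Groups]
{Automorphisms of Finite-Step Solvable Galois Groups of Number Fields}
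\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
    For $m\ge 3$ we show that every isomorphism between the maximal
    $m$-step solvable pro-$2$ Galois groups of two number fields is
    induced by a unique field isomorphism. For the full $m$-step
    solvable groups this fails for every $m\ge2$, and we compute their
    outer automorphism groups. This settles a question of Sa\"\i di
    and Tamagawa. Granting the recently announced algebraic
    independence of $2$-adic logarithms, we also show that a number
    field is determined by its maximal metabelian pro-$2$ Galois group.
\end{abstract}


\maketitle

By the theorem of Neukirch and Uchida \cite{Ne,U}, an isomorphism
between the absolute Galois groups of two number fields comes from a
unique isomorphism of their algebraic closures. A basic problem is to
decide how small a quotient of the Galois group keeps this property.
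The abelianization does not even determine the field \cite{AS}, and
neither does the maximal two-step nilpotent quotient \cite{KP}.
Sa\"\i di and Tamagawa \cite{ST} proved that the maximal three-step
solvable quotient does. They also proved that an isomorphism of the
maximal $(m+3)$-step solvable quotients comes from the fields once it
is reduced to the $m$-step quotients. We say that three steps are
\emph{lost}. They asked whether the two-step quotient determines the
field, and whether the loss can be lowered to two, one or zero
\cite[\S0, Questions 1 and 2]{ST}.

Mao has lowered the loss to two \cite[Corollary 3.3]{Ma}. (See
\cite{KS} for other quotients. A further solvable version, by
Tachihara and Tsujimura, is cited in \cite{Met}; we have not seen it.)
Shimizu \cite{Sh} treats the maximal pro-$p$ quotient, with no bound on
the derived length, under the weak $p$-adic Schanuel conjecture. He
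also announces an unconditional proof for fields containing the group
$\mu_p$ of $p$th roots of unity.

These arguments work by locating decomposition groups, and the last
steps of the derived series are used up in doing so. Here we locate
decomposition groups only in abelian quotients, and we study the last
step as a Galois module. Equivariant Kummer theory shows that an
automorphism must act on this module through the center of a completed
group ring. Whether a step is lost then depends only on that center.

All number fields lie in a fixed algebraic closure $\Qb$. Let $\Sigma$
be a nonempty set of primes, $K_m$ the maximal $m$-step solvable
pro-$\Sigma$ extension of a number field $K$, and
$G_K^m=\Gal(K_m/K)$. A field isomorphism $\tau:K_m\to K'_m$ with
$\tau K=K'$ induces an isomorphism $\tau_*:G_K^m\to G_{K'}^m$,
$g\mapsto\tau g\tau^{-1}$.

\begin{theorem}\label{th:prop}
    Let $\Sigma=\{p\}$ and $m\ge3$, and let $K$ and $K'$ be number
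    fields containing $\mu_p$. Then every isomorphism of profinite
    groups $G_K^m\to G_{K'}^m$ equals $\tau_*$ for a unique $\tau$.
\end{theorem}

For $p=2$ there is no condition on the fields. Letting $m\to\infty$
gives the unconditional statement announced in \cite{Sh}.

For the general case, call $\Sigma$ \emph{admissible} for $K$ if
$\mu_\ell\subset K_1$ for all $\ell\in\Sigma$. The sets $\{2\}$ and
$\{2,3\}$ and the set of all primes are admissible for every $K$. We
write $p$ for the least prime in $\Sigma$; admissibility forces
$\mu_p\subset K$. Put $\Z_\Sigma=\prod_{\ell\in\Sigma}\Z_\ell$. For a
pro-$\Sigma$ group $Q$, let $C(Q)$ be the group of central units of
augmentation $1$ in $\Z_\Sigma[[Q]]$. It contains the center $Z(Q)$.

We fix an embedding $\Qb\subset\C_p$ and write $\log$ for the $p$-adic
logarithm with $\log p=0$. In one case we use the weak $p$-adic
Schanuel conjecture:
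\begin{quote}
    $(S_p)$\quad Logarithms of nonzero algebraic numbers that are
    linearly independent over $\Q$ are algebraically independent.
\end{quote}
A proof of $(S_p)$ has been announced by OpenAI (see \cite[\S3]{Sh}).
As in \cite{Sh}, we keep it as an explicit hypothesis.

\begin{theorem}\label{th:main}
    Let $\Sigma$ be admissible for $K$ and $K'$, and let $m\ge2$. If
    $m=2$, assume that $\Sigma$ is the set of all primes or that
    $(S_p)$ holds. Put $Q=G_K^{m-1}$.
    \begin{enumerate}
        \item\label{it:m1} Every isomorphism $G_K^m\to G_{K'}^m$ has
        the form $\tau_*\circ\alpha$, where $\alpha\in\Aut(G_K^m)$
        induces the identity on $Q$.
        \item\label{it:m2}
        $\Out(G_K^m)\simeq \bigl(C(Q)/Z(Q)\bigr)\rtimes\Aut(K)$.
        \item\label{it:m3} The group $C(Q)/Z(Q)$ is trivial if
        $|\Sigma|=1$ and $m\ge3$, and is infinite otherwise.
    \end{enumerate}
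\end{theorem}

In the setting of \cite{ST}, where $\Sigma$ is the set of all primes,
the optimal loss is therefore exactly one step, and (\ref{it:m2})
describes what is lost. The case $\Sigma=\{2\}$, $m=2$ gives the
following, in which the derived length cannot be lowered.

\begin{corollary}\label{co:meta}
    Assume $(S_2)$. Two number fields whose maximal metabelian
    pro-$2$ Galois groups are isomorphic are isomorphic.
\end{corollary}

In Section~\ref{se:groups} we build automorphisms from central units.
In Section~\ref{se:brauer} we show that $G_K^m$ determines the Brauer
groups of the fields between $K$ and $K_{m-1}$, and we deduce a
correspondence of places compatible with Kummer theory. In
Section~\ref{se:char} we show that this correspondence comes from a
field isomorphism. In Section~\ref{se:module} we determine the
automorphisms that are trivial on $G_K^{m-1}$, and in
Section~\ref{se:proof} we prove Theorems~\ref{th:prop}
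and~\ref{th:main}.

\section{Groups and Central Units}\label{se:groups}

We write $B^{(\ell)}$ for the pro-$\ell$ part of an abelian profinite
group $B$. We write $I_G$ for the augmentation ideal of
$\Z_\Sigma[[G]]$. The first proposition rests on the Magnus embedding.

\begin{proposition}\label{pr:exist}
    Let $G$ be a pro-$\Sigma$ group, $N$ a closed abelian normal
    subgroup, and $Q=G/N$. For each $u\in C(Q)$ there is an
    automorphism of $G$ that induces the identity on $Q$ and acts as
    $u$ on $U^{\ab}$ for every open normal subgroup $U\supset N$.
\end{proposition}

\begin{proof}
    For a closed normal subgroup $U$ put $Y_U=I_G/I_UI_G$. There is an
    exact sequence of $\Z_\Sigma[[G/U]]$-modules
    \begin{equation*}
        0\to U^{\ab}\to Y_U\xrightarrow{\ \partial\ } I_{G/U}\to0,
    \end{equation*}
    whose first map is $g\mapsto g-1$ (see \cite[\S V.6]{NSW}). Let
    $d:G\to Y_N$ be the crossed homomorphism $g\mapsto g-1$, and let
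    $\bar g$ denote the image of $g$ in $Q$. By exactness,
    $g\mapsto(d(g),\bar g)$ identifies $G$ with the subgroup
    $\{(y,q):\partial y=q-1\}$ of $Y_N\rtimes Q$.

    Choose $y_0\in Y_N$ with $\partial y_0=u-1$, and set
    \begin{equation*}
        d'(g)=u\,d(g)-(\bar g-1)y_0.
    \end{equation*}
    Since $u$ is central, $d'$ is a crossed homomorphism and
    $\partial d'(g)=\bar g-1$. Hence $g\mapsto(d'(g),\bar g)$ is an
    endomorphism of $G$. It is the identity on $Q$ and is $u$ on $N$,
    so it is an automorphism. For $g\in U\supset N$ the term
    $(\bar g-1)y_0$ vanishes in $Y_U$, which gives the last assertion.
\end{proof}

\begin{proposition}\label{pr:center}
    Let $Q$ be a pro-$\Sigma$ group and $p\in\Sigma$.
    \begin{enumerate}
        \item\label{it:c1} If $\Sigma=\{p\}$ and every open subgroup
        of $Q$ has trivial centralizer, then $C(Q)=1$.
        \item\label{it:c2} If $Q$ has a nontrivial closed normal
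        pro-$\ell$ subgroup with $\ell\ne p$, then $C(Q)$ is infinite.
        \item\label{it:c3} If $Q$ is abelian and $Q^{(p)}$ has an
        element of infinite order, then $C(Q)/Q$ is infinite.
    \end{enumerate}
\end{proposition}

\begin{proof}
    (\ref{it:c1}). Let $u\in C(Q)$, let $V$ be an open normal
    subgroup, and let $g\notin V$ and $k\ge1$. Each element of $gV$
    has infinitely many $V$-conjugates. By compactness there is an
    open normal subgroup $V_1\subset V$ of $Q$ such that all orbits of
    $V$ on $gV/V_1$ under conjugation have size at least $p^k$, and
    hence divisible by $p^k$. The coefficients of $u$ in
    $\Z_p[Q/V_1]$ are constant on these orbits, so the coefficient of
    $gV$ in $\Z_p[Q/V]$ is divisible by $p^k$. Since $k$, $g$ and $V$
    are arbitrary, $u=1$.

    In the other two parts we give the $\Z_p[[Q]]$-component of a unit
    and take its remaining components to be $1$.

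    (\ref{it:c2}). The Haar measure of the subgroup is a central
    idempotent $e\ne1$ of $\Z_p[[Q]]$ with augmentation $1$. Take the
    units $e+a(1-e)$, $a\in\Z_p^\times$.

    (\ref{it:c3}). Let $g\in Q^{(p)}$ have infinite order. The
    elements $1+a(g-1)$, $a\in\Z_p\setminus\{0,1\}$, are units of the
    local ring $\Z_p[[Q^{(p)}]]$. They all have support $\{1,g\}$, so
    they are distinct modulo $Q$.
\end{proof}

\section{Brauer Groups and Decomposition Groups}\label{se:brauer}

In Sections~\ref{se:brauer} and \ref{se:char} we suppose that $\Sigma$
is admissible for $K$ and $K'$, that $m\ge2$, and that
$\sigma:G_K^m\to G_{K'}^m$ is an isomorphism. For
$K\subset F\subset K_m$ we write $\sigma F$ for the corresponding
subfield of $K'_m$. The letter $n$ denotes a positive integer whose
prime factors lie in $\Sigma$. Put $A=G_K^1$ and $A'=G_{K'}^1$. By
admissibility $\mu_n\subset K_1$ for all $n$, so the cyclotomic
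character $\chi=(\chi_\ell)_{\ell\in\Sigma}$ is defined on $A$, and
likewise on $A'$.

Places are finite unless we say otherwise. For a place $v$ of $K$, let
$D_v\subset A$ be its decomposition group and $Z_v$ the fixed field of
$D_v$. We use the following standard facts.

Local reciprocity identifies $D_v$ with the pro-$\Sigma$ completion of
$K_v^\times$, and $D_v\cap D_{v_1}=1$ for $v\ne v_1$ (see
\cite[Propositions 1.1 and 1.3]{ST}). We let uniformizers correspond to
Frobenius elements $\Fr_v$. For $\ell\in\Sigma$, the group
$D_v^{(\ell)}$ has $\Z_\ell$-rank one if $v\nmid\ell$, and larger rank
if $v\mid\ell$. In the first case its inertia subgroup is both its
torsion subgroup and the kernel of $\chi_\ell$ on it. If $2\in\Sigma$,
then $Z_v$ has no real place, by weak approximation.

For an algebraic extension $F$ of $\Q$, the Brauer group $\Br(F)$
embeds in the product of the groups $\Br(F_w)$ over the finite and real
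places. Here $F_w$ is the union of the completions of the number fields
in $F$. For finite $w$, the $\ell$-primary part of $\Br(F_w)$ vanishes
if $\ell^\infty$ divides the local degree. Otherwise it is
$\Q_\ell/\Z_\ell$, and each of its elements comes from a class in
$\Br(F)$ of the same order, which can be taken to vanish at any other
given place. We write $\Br_\Sigma$ for the $\Sigma$-primary part.

\begin{proposition}\label{pr:h2}
    Let $K\subset F\subset K_{m-1}$, let $N=\Gal(K_m/K_{m-1})$, and
    let $B$ be $\Z/n$ or $\mu_n$. Inflation identifies
    $H^1(\Gal(K_m/F),B)$ with $H^1(F,B)$, and identifies the kernel of
    \begin{equation*}
        H^2(\Gal(K_m/F),B)\to H^2(N,B)
    \end{equation*}
    with $H^2(F,B)$.
\end{proposition}

\begin{proof}
    Put $M=K_{m-1}$ and $H=\Gal(M/F)$. Then $H^1(N,B)=H^1(M,B)$.
    Moreover $H^2(M,B)=0$, because $M$ contains $\mu_{\ell^\infty}$
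    for all $\ell\in\Sigma$. Compare the Hochschild--Serre spectral
    sequences of $K_m/M/F$ and $\Qb/M/F$. The first assertion follows
    from the five-term sequences. The kernel in question and
    $H^2(F,B)$ each occupy the middle position in an exact sequence
    \begin{equation*}
        H^1(M,B)^H\to H^2(H,B)\to\ast\to H^1(H,H^1(M,B))\to H^3(H,B),
    \end{equation*}
    and the five lemma gives the second assertion.
\end{proof}

Thus $\sigma$ induces isomorphisms $H^2(F,\Z/n)\to H^2(\sigma F,\Z/n)$,
compatible with restriction and with the Galois actions. This lets us
run Neukirch's Brauer group argument \cite{Ne} inside $A$.

\begin{proposition}\label{pr:local}
    There is a unique bijection $\phi$ from the places of $K$ to those
    of $K'$ with $\sigma D_v=D_{\phi(v)}$. Moreover
    $\chi\circ\sigma=\chi$.
\end{proposition}

\begin{proof}
    Since $\mu_p\subset K$, we may identify $H^2(F,\Z/p)$ with
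    $\Br(F)[p]$. Call a closed subgroup of $A^{(p)}$ \emph{large} if
    $H^2(F,\Z/p)\ne0$ for the fixed field $F$ of each of its open
    subgroups. The fixed field of a small enough open subgroup has no
    real place. So the facts above show that a subgroup is large if
    and only if it contains an open subgroup of some $D_v^{(p)}$. Both
    $\sigma$ and $\sigma^{-1}$ preserve largeness, and the infinite
    groups $D_v^{(p)}$ meet pairwise trivially. Hence there is a
    unique bijection $\phi$ such that $\sigma D_v^{(p)}$ is
    commensurable with $D_{\phi(v)}^{(p)}$.

    Let $H$ be open in $D_v^{(p)}$, with fixed field $F\supset Z_v$.
    We claim that $D_v$ is the kernel of the action of $A$ on
    $\Br(F)[p]$. This Brauer group embeds in
    $\prod_{w\mid v}\Br(F_w)$, on which $D_v$ acts trivially. An
    element $g\notin D_v$ moves a place $w\mid v$ of $F$, so it moves
    any class that is nonzero at $w$ and zero at $gw$. This proves the
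    claim. Choosing $H$ so that $\sigma H$ is open in
    $D_{\phi(v)}^{(p)}$, we obtain $\sigma D_v=D_{\phi(v)}$.

    Now let $H$ be an open subgroup of $D_v$ such that $H$ and
    $\sigma H$ fix $\mu_n$, and let $F$ be its fixed field. The group
    $H^2(F,\Z/n)=\Hom(\mu_n,\Br(F))$ has an element of order $n$, and
    $D_v$ acts on it through $\chi^{-1}$. The same holds over $K'$.
    Therefore $\chi\circ\sigma\equiv\chi\pmod n$ on $D_v$. The groups
    $D_v$ generate $A$ topologically, so $\chi\circ\sigma=\chi$.
\end{proof}

It follows that $\sigma$ also transports cohomology with coefficients
in $\mu_n$. For a finite extension $L$ of $K$ in $K_{m-1}$ we obtain
isomorphisms $\Br_\Sigma(L)\to\Br_\Sigma(\sigma L)$ and
$J_L\to J_{\sigma L}$, where
\begin{equation*}
    J_L=\varprojlim_n L^\times/L^{\times n}=\varprojlim_n H^1(L,\mu_n).
\end{equation*}
We denote both by $\sigma$. If $v$ splits completely in $L$ and
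$w\mid v$, then $L_w=K_v$, and each $x\in J_L$ has a local component
$x_w\in D_v$. We write $D_v$ additively.

\begin{proposition}\label{pr:kummer}
    Let $L/K$ be a finite extension in $K_{m-1}$ and $v$ a place of
    $K$.
    \begin{enumerate}
        \item\label{it:k1} The number of places of $L$ above $v$
        equals the number of places of $\sigma L$ above $\phi(v)$.
        \item\label{it:k2} If $v$ splits completely in $L$, then there
        are $a_{w'w}\in\Z_\Sigma$ such that
        \begin{equation*}
            (\sigma x)_{w'}=\sum_{w\mid v}a_{w'w}\,\sigma(x_w)
            \qquad\text{for all $x\in J_L$ and $w'\mid\phi(v)$.}
        \end{equation*}
    \end{enumerate}
\end{proposition}

\begin{proof}
    (\ref{it:k1}). The places above $v$ split completely in $LZ_v/L$.
    At every other place, finite or infinite, the local group
    $\Br_\Sigma$ of $LZ_v$ vanishes. Hence the surjection
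    $\Br_\Sigma(L)\to\bigoplus_{w\mid v}\Br_\Sigma(L_w)$ has the same
    kernel as restriction to $LZ_v$. Since
    $\sigma Z_v=Z_{\phi(v)}$, we see that $\sigma$ induces an
    isomorphism
    \begin{equation*}
        \bigoplus_{w\mid v}\Br_\Sigma(L_w)\to
        \bigoplus_{w'\mid\phi(v)}\Br_\Sigma((\sigma L)_{w'}).
    \end{equation*}
    The local invariant identifies each summand with the
    $\Sigma$-primary part of $\Q/\Z$, so the numbers of summands agree.

    (\ref{it:k2}). Let $(a_{w'w})$ be the matrix of this isomorphism.
    Let $\eta'\in\Hom(A',\Z/n)$ and $\eta=\eta'\circ\sigma$. Then
    $\sigma(\eta\cup x)=\eta'\cup\sigma x$. (These cup products lie in
    the kernels of Proposition~\ref{pr:h2}, because $\eta$ vanishes on
    $N$.) The invariant of $\eta\cup x$ at $w$ is $\eta(x_w)/n$, up to
    a universal sign. Thus $\eta'$ takes the same value on the two
    sides of the asserted identity. The characters $\eta'$ separate
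    the points of $A'$.
\end{proof}

\section{The Residue Characteristic}\label{se:char}

We continue with the assumptions of Section~\ref{se:brauer}, and show
that $\sigma$ agrees on $A$ with a field isomorphism.

\begin{definition*}
    A rational prime $q$ is \emph{matched} if it splits completely in
    $KK'$ and there is a place $v\mid q$ of $K$ with $\phi(v)\mid q$.
\end{definition*}

The next proposition is of the same kind as the reconstruction
theorems in \cite{CSLMS} and \cite[\S4]{Sh}.

\begin{proposition}\label{pr:ident}
    If the matched primes have positive upper Dirichlet density, then
    $\sigma$ agrees on $A$ with some $\tau_*$.
\end{proposition}

\begin{proof}
    Let $E$ be the Galois closure of $KK'$ over $\Q$, and write $G_E$
    and $G_\Q$ for the absolute Galois groups. For $g\in G_\Q$ let
    $e_g:G_E\to A^{(p)}$ send $h$ to the image of $g^{-1}hg$, and
    define $e'_g:G_E\to A'^{(p)}$ in the same way. There are only
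    finitely many distinct homomorphisms
    \begin{equation*}
        f_{g,g'}=\sigma\circ e_g-e'_{g'}:G_E\to A'^{(p)}.
    \end{equation*}
    Let $h$ be a Frobenius element at a place $\fQ$ of $\Qb$ above a
    matched prime $q\ne p$, with $v$ as in the definition. Choose $g$
    and $g'$ so that $g^{-1}\fQ\mid v$ and $g'^{-1}\fQ\mid\phi(v)$. By
    Proposition~\ref{pr:local}, $f_{g,g'}(h)$ lies in
    $D_{\phi(v)}^{(p)}$ and is killed by $\chi_p$. So it lies in the
    inertia subgroup.

    An open subgroup $V$ of $A'^{(p)}$ contains almost all inertia
    subgroups. By Chebotarev's theorem, the Haar measure in $G_\Q$ of
    the open, closed and conjugation-invariant set
    $\bigcup f_{g,g'}^{-1}(V)$ is therefore at least the upper density
    of the matched primes. As $V$ shrinks, these sets decrease to
    $\bigcup\ker f_{g,g'}$. Hence some $\ker f_{g,g'}$ has positive
    measure, and so is open.

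    Composing $\sigma$ with field isomorphisms, we may replace $K$ by
    $gK$ and $K'$ by $g'K'$, and so assume $g=g'=1$. For any place
    $\fQ$ of $\Qb$, an open subgroup of its decomposition group lies
    in $\ker f_{1,1}$. Therefore $\phi(\fQ|_K)=\fQ|_{K'}$. In
    particular, two places of $E$ agree on $K$ if and only if they
    agree on $K'$. Applying this above a prime that splits completely
    in $E$ gives $\Gal(E/K)=\Gal(E/K')$. So $K=K'$, and $\phi$ is the
    identity.

    Finally let $\ell\in\Sigma$. Since $\sigma$ preserves $\chi_\ell$,
    the endomorphism $\sigma-1$ of $A^{(\ell)}$ carries $D_v^{(\ell)}$
    into its inertia subgroup for each $v\nmid\ell$. Its composite
    with any finite quotient map thus kills almost all $D_v^{(\ell)}$,
    and is zero by Chebotarev's theorem. Hence $\sigma$ is the
    identity on $A$.
\end{proof}

If $\Sigma$ is the set of all primes, then the ranks of the groups
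$D_v^{(\ell)}$ show that $\phi$ preserves residue characteristics, and
Proposition~\ref{pr:ident} applies. In general we need transcendence
theory. We use the following case of Waldschmidt's theorem
\cite[Th\'eor\`eme 2.1.p]{W}:
\begin{quote}
    (W)\quad An $a\times b$ matrix whose entries are the logarithms of
    $ab$ multiplicatively independent algebraic $p$-adic units has
    rank at least $ab/(a+b)$. In particular its rank is $b$ if
    $a>b(b-1)$.
\end{quote}
The idea of comparing places by means of $p$-adic logarithms is
attributed in \cite{Sh} to Takahashi, and (W) is put to a similar use
in \cite{OAI}. We apply it to a single place in infinitely many cyclic
extensions.

\begin{proposition}\label{pr:three}
    If $m\ge3$, then the matched primes contain a set of positive
    density.
\end{proposition}

\begin{proof}
    Let $L/K$ be a finite extension in $K_1$. Its maximal metabelian
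    pro-$\Sigma$ extension lies in $K_3$, so
    Proposition~\ref{pr:local} applies to $L$ and $\sigma L$. The
    resulting bijections of places are compatible as $L$ varies, and
    we denote them all by $\phi$.

    Put $k=\Q(\mu_{2p})$, a CM field in which $p$ is totally ramified.
    Put $F=Kk$ and $F'=\sigma F$. Let $v'$ be a place of $F'$ with
    $F'_{v'}=\Q_{q'}$ and $q'\ne p$. Let $v=\phi^{-1}(v')$ lie above
    $q$; comparing ranks gives $q\ne p$. It suffices to prove
    $q=q'$, for then every prime other than $p$ that splits completely
    in $FF'$ is matched. Suppose that $q\ne q'$.

    Let $r$ run over the infinitely many primes that are unramified in
    $F$ and split completely in $\Q(\mu_{4p},p^{1/p},q^{1/p})$. Let
    $E_r\subset\Q(\mu_r)$ be the subfield of degree $p$. It is real,
    and $p$ and $q$ split completely in it. Put $L_r=FE_r$ and
    $L'_r=\sigma L_r$. The fields $L'_r$ are linearly disjoint cyclic
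    extensions of $F'$ of degree $p$, in which $v'$ and all places
    above $p$ split completely.

    We first construct characters whose restrictions at $p$ do not
    depend on $r$. For an ideal $\mathfrak a$ of the CM field $kE_r$
    with $\mathfrak a^h=(a)$, put
    $\psi(\mathfrak a)=h^{-1}\log(a/\bar a)$. This is well defined and
    vanishes if $\mathfrak a=\bar{\mathfrak a}$, because a unit all of
    whose absolute values are $1$ is a root of unity. In particular
    $\psi$ vanishes on the primes above $p$. Let $\fP$ be the place of
    $kE_r$ induced by $\Qb\subset\C_p$; the completion at $\fP$ is
    $\Q_p(\mu_{2p})$. For an id\`ele $y$ with ideal $(y)$, the formula
    \begin{equation*}
        y\mapsto\psi((y))-\log(y_\fP/\bar y_\fP)
    \end{equation*}
    defines a continuous $\C_p$-valued homomorphism that vanishes on
    principal id\`eles. Composing with the norm from $L_r$ and using
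    class field theory, we obtain a nonzero homomorphism
    $\lambda_r:G_{L_r}^1\to\C_p$.

    Let $\fp\mid p$ be a place of $F$. Exactly one place of $L_r$ lies
    above both $\fp$ and $\fP$. There $\lambda_r$ restricts to a
    character of $D_\fp\subset G_F^1$ that is independent of $r$. At
    the other places above $\fp$ it restricts to zero. Consequently
    $\lambda'_r=\lambda_r\circ\sigma^{-1}$ has the same shape: above
    each place $\fp'\mid p$ of $F'$ there is one distinguished place
    of $L'_r$, where $\lambda'_r$ restricts to a character of
    $D_{\fp'}$ independent of $r$, and at the others it restricts to
    zero.

    On local units this character is $\sum_\rho c_\rho\log\rho$, where
    $\rho$ runs over the embeddings $F'\to\C_p$ inducing $\fp'$ and
    $c_\rho\in\C_p$. This defines $c_\rho$ for every embedding $\rho$
    of $F'$. The $c_\rho$ are not all zero, since otherwise
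    $\lambda'_r$ would be everywhere unramified and hence zero. Let
    $\rho_r$ be the extension of $\rho$ to $L'_r$ that induces the
    distinguished place.

    Next we evaluate at Frobenius elements. In $D_{v'}^{(p)}$ modulo
    torsion we have $\sigma\Fr_v=t\Fr_{v'}$ for some $t\in\Z_p^\times$.
    Choose $w_r\mid v$ in $L_r$ and put $w'_r=\phi(w_r)$. Since $v$
    and $v'$ split completely, $\sigma\Fr_{w_r}=t\Fr_{w'_r}$ in the
    same sense, with the same $t$. Choose $h\ge1$, $x_r\in L'_r$ and
    $b_r\in kE_r$ with
    \begin{equation*}
        (x_r)=(w'_r)^h,\qquad (b_r)=N_{L_r/kE_r}(w_r)^h,
    \end{equation*}
    and put $y_r=b_r/\bar b_r$. Then $h\lambda_r(\Fr_{w_r})=\log y_r$.
    Since $\lambda'_r$ kills the principal id\`ele $x_r$, we obtain
    \begin{equation}\label{eq:rel}
        \log y_r+\sum_\rho t\,c_\rho\log\rho_r(x_r)=0
        \qquad\text{for all $r$.}
    \end{equation}
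    If $v|_k$ is fixed by complex conjugation, then so is $(b_r)$, and
    $\log y_r=0$ for all $r$. In that case we discard the numbers
    $y_r$.

    We claim that the remaining numbers $y_r$ and $\rho_r(x_r)$, with
    $r$ in any finite set, are multiplicatively independent. Fix $r$
    and $\rho$. By linear disjointness and complete splitting, there
    is a place of $\Qb$ above $\rho_r(w'_r)$ that lies above no
    $\rho_s(w'_s)$ with $s\ne r$. Because $F'_{v'}=\Q_{q'}$, it lies
    above no $\tilde\rho(v')$ with $\tilde\rho\ne\rho$. Because
    $q\ne q'$, it divides no conjugate of any $b_s$. So $\rho_r(x_r)$
    is the only one of our numbers with nonzero valuation there.
    Similarly, if $v|_k$ is not fixed by conjugation, there is a place
    of $\Qb$ above $v|_k$ that divides $b_r$, no other $b_s$, and no
    $\bar b_s$. There only $y_r$ has nonzero valuation. The claim
    follows.

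    Now (\ref{eq:rel}) is a nontrivial linear relation among the
    columns of a matrix of logarithms with arbitrarily many rows. This
    contradicts (W).
\end{proof}

When $m=2$ we no longer know the decomposition groups over extensions
of $K$. If there is a complex place we can follow
\cite[Proposition 3.4]{Sh}, which uses only abelian information. For
totally real fields we use Proposition~\ref{pr:kummer} at the places
above $2$.

\begin{proposition}\label{pr:two}
    If $(S_p)$ holds, then the matched primes contain a set of
    positive density.
\end{proposition}

\begin{proof}
    Suppose first that $K$ or $K'$ has a complex place. Then there is
    a homomorphism $\lambda:A\to\Q_p$ that is not a multiple of
    $\log\chi_p$. Put $\lambda'=\lambda\circ\sigma^{-1}$. By
    reciprocity there are constants $c_\rho$, indexed by the
    embeddings of $K$, such that
    $h\lambda(\Fr_v)=\sum c_\rho\log\rho(x)$ whenever $v\nmid p$ and
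    $(x)=v^h$. There are similar constants $c'_{\rho'}$ for
    $\lambda'$, and they are not all equal. Let $T$ be the
    transcendence degree of the field generated by all these
    constants. Let $(x')=\phi(v)^{h'}$. Since $D_v^{(p)}$ has rank
    one, comparing $\lambda$ with $\log\chi_p$ on it gives
    \begin{equation}\label{eq:ratio}
        \frac{\sum c'_{\rho'}\log\rho'(x')}{\sum\log\rho'(x')}=
        \frac{\sum c_\rho\log\rho(x)}{\sum\log\rho(x)}.
    \end{equation}

    Suppose that infinitely many primes split completely in $KK'$ but
    are not matched. Then we can choose places $v_0,\dots,v_T$ prime
    to $p$ such that the $\phi(v_i)$ lie above distinct completely
    split primes, none of which lies below any $v_j$. Let $x_i$ and
    $x'_i$ be the corresponding elements. By their valuations, the
    numbers $\rho'(x'_i)$ are multiplicatively independent modulo the
    group generated by the $\rho(x_j)$. By $(S_p)$ their logarithms
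    are algebraically independent over the field generated by the
    $\log\rho(x_j)$. Adjoining the constants to this field lowers
    their transcendence degree by at most $T$. But (\ref{eq:ratio})
    then gives $T+1$ nontrivial linear relations in disjoint sets of
    these logarithms, a contradiction.

    Suppose now that $K$ and $K'$ are totally real, so that $p=2$. Let
    $r\equiv7\pmod8$ be a prime that splits completely in $KK'$. Such
    primes have positive density, and we show that almost all of them
    are matched. Put $L_r=K(\sqrt{-r})$ and $L'_r=\sigma L_r$. The
    places above $2$ split in $L_r/K$, and hence in $L'_r/K'$. The
    places ramified in $L'_r/K'$ are the $\phi(v)$ with $v\mid r$.

    The field $L'_r$ is a CM field. Indeed, a number field $L$ between
    $K$ and $K_1$ has a real place if and only if $H^2(F,\Z/2)\ne0$
    for the fixed field $F$ of some involution in $\Gal(K_1/L)$, and
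    $\sigma$ preserves this condition.

    Let $\fp$ be the place of $\Q(\sqrt{-r})$ induced by
    $\Qb\subset\C_2$. Write $\fp^h=(\pi)$, and put
    \begin{equation*}
        y_r=\pi/\bar\pi,\qquad \theta_r=h^{-1}\log y_r.
    \end{equation*}
    For $v\mid2$ let $e_v$ and $f_v$ be the images in
    $D_v^{(2)}\otimes\C_2$ of $2\otimes1$ and $5\otimes(\log5)^{-1}$.
    The components of $y_r$ at the two places of $L_r$ above $v$ are
    $\pm h(e_v+\theta_rf_v)$. On $D_{\phi(v)}^{(2)}\otimes\C_2$ we
    take as coordinates the valuation and the logarithms of the
    embeddings of $K'_{\phi(v)}$. Let $\Omega$ be the field generated
    by the coordinates of all $\sigma e_v$ and $\sigma f_v$. It is
    independent of $r$; let $T$ now denote its transcendence degree.

    For each $v\mid2$ choose a place $w'_v$ of $L'_r$ above $\phi(v)$,
    and put $x_v=a/\bar a$, where $a$ generates a positive power of
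    $w'_v$. The $x_v$ form a basis of the subspace $W$ of
    $\mathcal O_{L'_r}[1/2]^\times\otimes\C_2$ on which complex
    conjugation acts by $-1$. Let $\Theta$ be the set of
    $\theta\in\C_2$ for which there is a nonzero $z\in W$ with
    \begin{equation}\label{eq:wedge}
        z_{w'_v}\wedge(\sigma e_v+\theta\,\sigma f_v)=0
        \qquad\text{for all $v\mid2$.}
    \end{equation}
    This system is linear in $z$, so $\Theta$ is the common zero set
    of its maximal minors. These are polynomials in $\theta$ over the
    field $\Omega_r$ generated over $\Omega$ by the logarithms of the
    conjugates of the $x_v$.

    We claim that $\theta_r\in\Theta$. Let $z$ be the pro-$2$
    component of $\sigma y_r\in J_{L'_r}$. It has infinite order and
    is inverted by conjugation. Its valuation therefore vanishes at
    the places that do not split over $K'$. At a split place prime to
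    $2$, Proposition~\ref{pr:kummer}(\ref{it:k2}) shows that the
    component of $z$ is torsion, so the valuation again vanishes.
    Since the class group is finite, $z$ lies in
    $\mathcal O_{L'_r}[1/2]^\times\otimes\Z_2$ and defines a nonzero
    element of $W$. Proposition~\ref{pr:kummer}(\ref{it:k2}) at the
    places above $2$ now gives (\ref{eq:wedge}) with
    $\theta=\theta_r$.

    We claim next that $0\notin\Theta$. The character $\log\chi_2$
    kills $e_v$, hence also $\sigma e_v$, and on local multiplicative
    groups it is $-\log$ of the norm to $\Q_2$. So it suffices to show
    that the matrix
    \begin{equation*}
        \Bigl(\,\sum_{\rho\text{ inducing }w'_v}
        \log\rho(x_{v_1})\Bigr)_{v,v_1}
    \end{equation*}
    is nonsingular. This is the nonvanishing of Gross's regulator
    \cite{Gr}, a known consequence of $(S_2)$, and we recall the
    argument. All complex absolute values of the numbers $\rho(x_v)$
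    are $1$, so $\log$ is injective modulo torsion on the group they
    generate. Thus $\log a\mapsto\ord_2a$ defines a $\Q$-linear form
    on the span of their logarithms. By $(S_2)$ it extends to a ring
    homomorphism on the $\Q$-algebra generated by that span. This
    homomorphism turns the matrix into an invertible diagonal matrix.

    The two claims show that $\theta_r$ is algebraic over $\Omega_r$.
    Suppose that infinitely many $r$ are not matched. Then we can
    choose distinct $r_0,\dots,r_T$ such that no $\phi(v)$ with
    $v\mid r_j$ lies above any $r_i$. The Galois closure $E$ over $\Q$
    of the compositum of the $L'_{r_j}$ is then unramified at every
    $r_i$. So there is an inertia element at $r_i$ that inverts
    $y_{r_i}$ and fixes $E$ and the other $y_{r_j}$. Hence the
    $y_{r_i}$ are multiplicatively independent modulo $E^\times$. By
    $(S_2)$, the $T+1$ numbers $\theta_{r_i}$ are algebraically
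    independent over $\Q(\log E^\times)$. Yet they are algebraic over
    $\Omega(\log E^\times)$, a contradiction.
\end{proof}

\section{The Galois Modules $X_L$}\label{se:module}

In this section $\Sigma$ is admissible for $K$ and $m\ge2$, and we use
nothing from Section~\ref{se:char}. Put $G=G_K^m$, $Q=G_K^{m-1}$ and
$N=\Gal(K_m/K_{m-1})$. Let $\Aut_Q(G)$ be the group of automorphisms of
$G$ that induce the identity on $Q$.

By a \emph{level} we mean a finite Galois extension $L/K$ in
$K_{m-1}$. For a level $L$ put $\Delta=\Gal(L/K)$ and
$X_L=\Gal(K_m/L)^{\ab}$. This is the Galois group of the maximal
abelian pro-$\Sigma$ extension of $L$, and $N=\varprojlim X_L$. The
group $\Aut_Q(G)$ acts on $X_L$ by $\Delta$-module automorphisms. If
$\mu_n\subset L$, we have the perfect Kummer pairing
\begin{equation*}
    \langle\cdot,\cdot\rangle:X_L/n\times L^\times/L^{\times n}\to\mu_n.
\end{equation*}
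It satisfies $\langle\delta g,\delta x\rangle=\delta\langle g,x\rangle$
for $\delta\in\Delta$, and
$\langle\alpha g,\alpha x\rangle=\langle g,x\rangle$ for
$\alpha\in\Aut_Q(G)$. We write $R=(\Z/n)[\Delta]$, and call
$g\in X_L/n$ \emph{free} if its annihilator in $R$ is zero. Finally,
let $K^*=K(\sqrt{-1})$ if $2\in\Sigma$, and $K^*=K$ otherwise.

\begin{proposition}\label{pr:modules}
    Let $L$ be a level.
    \begin{enumerate}
        \item\label{it:x1} If $\mu_n\subset L$, then every open
        subgroup of $X_L/n$ contains an infinite sequence of
        $R$-linearly independent elements.
        \item\label{it:x2} If $K^*\subset L$, then
        $H^1(\Gal(L/K^*),X_L)=0$.
        \item\label{it:x3} Let $K^*\subset L$, $\ell\in\Sigma$ and
        $k\ge1$. There is a level $L^+\supset L$, linearly disjoint
        from $L(\mu_{\ell^\infty})$ over $L$, such that
        $X_{L^+}\to X_L$ carries the $\Gal(L^+/L)$-invariants into
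        $\ell^kX_L$.
        \item\label{it:x4} Every open subgroup of $G$ has trivial
        centralizer.
    \end{enumerate}
\end{proposition}

\begin{proof}
    (\ref{it:x1}). Fix a generator $\zeta$ of $\mu_n$. For a place $w$
    of $L$ define $g_w$ by $\langle g_w,x\rangle=\zeta^{\ord_wx}$.
    These elements are independent over $\Z/n$ by weak approximation,
    and $\delta g_w=\chi(\delta)g_{\delta w}$. An open subgroup
    contains almost all of them. Take one $w$ above each of infinitely
    many places of $K$ that split completely in $L$.

    (\ref{it:x2}) and (\ref{it:x3}). For $\ell\in\Sigma$, the absolute
    Galois group of $K^*$ has strict cohomological $\ell$-dimension
    $2$ \cite[\S X.2]{NSW}. By \cite[(3.6.4)]{NSW} this gives
    (\ref{it:x2}), which is a form of Hilbert 90 for id\`ele classes.
    It also shows that the invariants in (\ref{it:x3}) are the image
    of the transfer $X_L\to X_{L^+}$. Their image in $X_L$ is
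    therefore $[L^+:L]X_L$. Take for $L^+$ the compositum of $L$ with
    the subfield of degree $\ell^k$ of $\Q(\mu_r)$, where
    $r\equiv1\pmod{\ell^k}$ is a prime unramified in $L$.

    (\ref{it:x4}). Let $z$ centralize an open subgroup. For each level
    $L$ it acts trivially on an open subgroup of $X_L/p$, so its image
    in $\Delta$ is trivial by (\ref{it:x1}). Thus $z\in N$. For all
    large $L$, the image of $z$ in $X_{L^+}$ is invariant under
    $\Gal(L^+/L)$. By (\ref{it:x3}) its image in $X_L$ is divisible by
    every $\ell^k$, and so is zero. Hence $z$ is trivial.
\end{proof}

We can now determine $\Aut_Q(G)$. Proposition~\ref{pr:kummer} and
Chebotarev's theorem show that an automorphism preserves every cyclic
submodule of $X_L/n$. The supply of free elements then forces it to be
multiplication by a single element of $R$.

\begin{theorem}\label{th:module}
    For each $\alpha\in\Aut_Q(G)$ there is a unique $u(\alpha)\in C(Q)$
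    such that $\alpha$ acts as $u(\alpha)$ on $X_L/n$ whenever $L$ is
    a level containing $\mu_n$. The sequence
    \begin{equation*}
        1\to N\to\Aut_Q(G)\xrightarrow{\ u\ }C(Q)\to1
    \end{equation*}
    is exact, where $N$ acts on $G$ by conjugation.
\end{theorem}

\begin{proof}
    Fix $L$ and $n$ with $\mu_n\subset L$. We first show that
    \begin{equation}\label{eq:cyclic}
        \alpha g\in Rg\qquad\text{for all $g\in X_L/n$.}
    \end{equation}
    Put $\beta=\alpha^{-1}$, and let $B$ be a finite $\Delta$-submodule
    of $L^\times/L^{\times n}$. By Chebotarev's theorem there is a
    place $w\nmid n$ of $L$, split completely over $K$, such that the
    classes in $B\cdot\beta B$ are represented by units at $w$ and
    $\Fr_w$ acts on their $n$th roots as $g$ does. Let $v=w|_K$, and
    let $\eta:D_v\to\mu_n$ be a character extending the $n$th power
    residue symbol on units. Then $\langle g,x\rangle=\eta(x_w)$ for
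    $x\in B\cdot\beta B$.

    The automorphism $\beta$ is the identity on $A$, and
    $x_{\delta^{-1}w}=(\delta x)_w$. So
    Proposition~\ref{pr:kummer}(\ref{it:k2}) provides
    $a_\delta\in\Z_\Sigma$ with
    $(\beta x)_w=\sum_\delta a_\delta(\delta x)_w$ for all $x\in J_L$.
    For $x\in B$ we deduce
    \begin{equation*}
        \langle\alpha g,x\rangle=\langle g,\beta x\rangle
        =\prod_\delta\langle g,\delta x\rangle^{a_\delta}
        =\langle sg,x\rangle,\qquad
        s=\sum_\delta a_\delta\chi(\delta)\delta^{-1}\in R.
    \end{equation*}
    Since $R$ is finite, one element $s$ serves for all $B$. This
    proves (\ref{eq:cyclic}).

    Fix a free element $g_1$ and write $\alpha g_1=sg_1$. Let $g_2$ be
    arbitrary. By Proposition~\ref{pr:modules}(\ref{it:x1}) there is a
    free element $g$ such that $Rg$ meets the finite module
    $Rg_1+Rg_2$ trivially. Write $\alpha g=s_0g$ and
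    $\alpha(g+g_i)=s_i(g+g_i)$ for $i=1,2$. Then
    $(s_0-s_i)g=s_ig_i-\alpha g_i\in Rg_i$. Hence $s_i=s_0$ and
    $\alpha g_i=s_0g_i$. Taking $i=1$ gives $s_0=s$, and taking $i=2$
    gives $\alpha g_2=sg_2$. So $\alpha$ acts on $X_L/n$ as $s$. The
    module is faithful and $\alpha$ commutes with $\Delta$, so $s$ is
    unique and central.

    As $L$ and $n$ grow, the transition maps between the modules
    $X_L/n$ have open images, which contain free elements. The
    elements $s$ are therefore compatible, and they define a central
    element $u(\alpha)\in\Z_\Sigma[[Q]]$. By uniqueness $u$ is
    multiplicative, so $u(\alpha)$ is a unit. The image of $X_L/n$ in
    $A/n$ is open, and it has exponent $n$ because $A$ maps onto
    $(\Z/n)^k$ for every $k$. On this image $\alpha$ acts trivially
    and $s$ acts through its augmentation. Hence $u(\alpha)\in C(Q)$.

    The map $u$ is surjective by Proposition~\ref{pr:exist}. The group
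    $N$ acts trivially on each $X_L$, and it embeds in $\Aut_Q(G)$ by
    Proposition~\ref{pr:modules}(\ref{it:x4}). It remains to show that
    if $u(\alpha)=1$, then $\alpha$ is conjugation by an element
    of~$N$.

    We claim that such an $\alpha$ acts trivially on $X_L$ for every
    level $L\supset K^*$. Let $\ell\in\Sigma$. Since $\alpha$ is
    trivial on $X_{L(\mu_{\ell^k})}/\ell^k$ for all $k$, the map
    $\alpha-1$ kills the kernel of $\chi_\ell$ on $X_L^{(\ell)}$. This
    holds at every level. Given $g\in X_L^{(\ell)}$ and $k\ge1$, take
    $L^+$ as in Proposition~\ref{pr:modules}(\ref{it:x3}), and choose
    $g^+\in X_{L^+}^{(\ell)}$ with $\chi_\ell(g^+)=\chi_\ell(g)$. Then
    $(\alpha-1)g$ is the image of $(\alpha-1)g^+$. The latter is
    invariant under $\Gal(L^+/L)$, because $\chi_\ell$ kills
    $\delta g^+-g^+$ for each $\delta$ in this group. Hence
    $(\alpha-1)g\in\ell^kX_L$ for all $k$, and the claim follows.

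    In particular $\alpha$ is trivial on $N$, so
    $c(g)=\alpha(g)g^{-1}$ defines a cocycle $c:Q\to N$. Put
    $Q^*=\Gal(K_{m-1}/K^*)$. By the claim, the composite of $c|_{Q^*}$
    with $N\to X_L$ is inflated from $\Gal(L/K^*)$. By
    Proposition~\ref{pr:modules}(\ref{it:x2}) it is the coboundary of
    an element of $X_L$. These elements form a nonempty compact set
    for each $L$, so $c|_{Q^*}$ is the coboundary of an element of
    $N=\varprojlim X_L$. After composing $\alpha$ with conjugation by
    an element of $N$, we may assume that $c$ vanishes on $Q^*$. Since
    $Q^*$ is normal in $Q$, the values of $c$ are then fixed by $Q^*$.
    They are trivial by Proposition~\ref{pr:modules}(\ref{it:x4}), and
    so $\alpha$ is the identity.
\end{proof}

\section{Proofs of Theorems~\ref{th:prop} and~\ref{th:main}}
\label{se:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
    (\ref{it:m1}). Let $\sigma:G_K^m\to G_{K'}^m$ be an isomorphism.
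    The matched primes have positive upper density. This was noted
    after Proposition~\ref{pr:ident} when $\Sigma$ is the set of all
    primes, and it follows from Proposition~\ref{pr:three} or
    \ref{pr:two} in the other cases. By Proposition~\ref{pr:ident} we
    may compose $\sigma$ with a field isomorphism and assume that
    $K=K'$ and that $\sigma$ is trivial on $G_K^1$. Then $\phi$ is the
    identity.

    Suppose that $\sigma$ is trivial on $G_K^j$, where $1\le j\le m-2$,
    and let $\alpha$ be the automorphism it induces on $G_K^{j+1}$. By
    induction it is enough to show that $\alpha$ is inner. Apply
    Theorem~\ref{th:module} with $j+1$ in place of $m$, and let
    $u=u(\alpha)\in C(G_K^j)$.

    Let $n>1$, let $L/K$ be finite Galois with
    $\mu_n\subset L\subset K_j$, and let $g\in X_L/n$ be free. Choose
    an open submodule of $X_L/n$ that meets $Rg$ trivially. Its fixed
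    field $F\subset K_{j+1}$ is finite and Galois over $K$, and we may
    regard $Rg$ as a subgroup of $\Gamma=\Gal(F/K)$. Since
    $F\subset K_{m-1}$, Proposition~\ref{pr:kummer}(\ref{it:k1})
    applies to $\sigma$ and to every field between $K$ and $F$. In
    particular the same places of $K$ split completely in $F$ and in
    $\sigma F$. Hence $\sigma F=F$, and $\alpha$ acts on $\Gamma$.

    The cyclic subgroup $P$ of $\Gamma$ generated by $g$ is a
    decomposition group above some place $v$ of $K$. For a subgroup
    $H\subset\Gamma$, we count the places above $v$ in the fixed
    fields of $H$ and $\alpha H$, and find
    \begin{equation*}
        |H\backslash\Gamma/P|=|\alpha H\backslash\Gamma/P|
        =|H\backslash\Gamma/\alpha^{-1}P|.
    \end{equation*}
    So the difference of the permutation characters of $\Gamma/P$ and
    $\Gamma/\alpha^{-1}P$ is orthogonal to every permutation
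    character. It is then orthogonal to itself, and is zero. Since $g$
    has a fixed point on $\Gamma/P$, it lies in a conjugate of
    $\alpha^{-1}P$. Thus $ug=\alpha g=a\delta g$ for some $a\in\Z/n$
    and $\delta\in\Gal(L/K)$.

    Because $g$ is free, $u=a\delta$ in $R$, and the augmentation
    gives $a=1$. As $L$ and $n$ are arbitrary, $u$ lies in $G_K^j$,
    and hence in its center. Conjugation by a lift of $u$ to
    $G_K^{j+1}$ is trivial on $G_K^j$ and has associated unit $u$. By
    Theorem~\ref{th:module} it differs from $\alpha$ by an inner
    automorphism. So $\alpha$ is inner, as required.

    (\ref{it:m2}). By (\ref{it:m1}), the permutation $\phi$ attached
    to an automorphism of $G_K^m$ is induced by an automorphism of
    $K$. The latter is unique, since only the identity of $K$ fixes
    every place. We obtain a homomorphism $\Out(G_K^m)\to\Aut(K)$. It
    is split, because an automorphism of $K$ extends to $K_m$ uniquely
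    up to an element of $G_K^m$. By (\ref{it:m1}) its kernel is the
    image of $\Aut_Q(G_K^m)$. Conjugation by $g\in G_K^m$ lies in
    $\Aut_Q(G_K^m)$ exactly when the image $\bar g$ of $g$ in $Q$ is
    central, and its associated unit is then $\bar g$. By
    Theorem~\ref{th:module} the kernel is $C(Q)/Z(Q)$.

    (\ref{it:m3}). If $m=2$, apply
    Proposition~\ref{pr:center}(\ref{it:c3}). Let $m\ge3$. By
    Proposition~\ref{pr:modules}(\ref{it:x4}), with $m-1$ in place of
    $m$, the open subgroups of $Q$ have trivial centralizers. In
    particular $Z(Q)=1$. If $\Sigma=\{p\}$, then $C(Q)=1$ by
    Proposition~\ref{pr:center}(\ref{it:c1}).

    If $\Sigma$ contains a prime $\ell\ne p$, consider the normal
    subgroup $\Gal(K_{m-1}/K_{m-2})^{(\ell)}$ of $Q$. It is
    nontrivial, because the $(m-1)$-fold iterated wreath product of
    cyclic groups of order $\ell$ has derived length $m-1$ and is a
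    Galois group over $K$. So $C(Q)$ is infinite by
    Proposition~\ref{pr:center}(\ref{it:c2}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:prop}]
    By Theorem~\ref{th:main}(\ref{it:m1}), an isomorphism has the form
    $\tau_*\circ\alpha$ with $\alpha\in\Aut_Q(G_K^m)$. Here $C(Q)=1$,
    so $\alpha$ is inner by Theorem~\ref{th:module} and can be
    absorbed into $\tau$.

    For uniqueness, let $\tau$ be an automorphism of $K_m$ with
    $\tau K=K$ and $\tau_*=1$. Then $\tau$ preserves every $D_v$, so
    it fixes every place of $K$ and is the identity on $K$. Thus
    $\tau$ is a central element of $G_K^m$, and $\tau=1$ by
    Proposition~\ref{pr:modules}(\ref{it:x4}).
\end{proof}

\begin{thebibliography}{CSLMS}

\bibitem[AS]{AS} A.~Angelakis and P.~Stevenhagen, \emph{Imaginary
quadratic fields with isomorphic abelian Galois groups}, ANTS X, Open
Book Series \textbf{1} (2013), 21--39.

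\bibitem[CSLMS]{CSLMS} G.~Cornelissen, B.~de Smit, X.~Li, M.~Marcolli
and H.~Smit, \emph{Characterization of global fields by Dirichlet
$L$-series}, Res. Number Theory \textbf{5} (2019).

\bibitem[Gr]{Gr} B.~H. Gross, \emph{$p$-adic $L$-series at $s=0$},
J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981), 979--994.

\bibitem[KP]{KP} P.~Koymans and C.~Pagano, \emph{Two-step nilpotent
extensions are not anabelian}, Math. Z. \textbf{306} (2024).

\bibitem[KS]{KS} I.~Karshon and M.~Shusterman,
\emph{Pro-$\ell$-by-cyclotomic and tamely ramified variants of the
Neukirch--Uchida theorem}, arXiv:2601.01251.

\bibitem[Ma]{Ma} Y.~Mao, \emph{Open homomorphisms between $m$-step
solvable Galois groups of number fields}, arXiv:2611.24495.

\bibitem[Met]{Met} \emph{Metabelian geometry of hyperbolic curves I},
arXiv:2612.06709.

\bibitem[Ne]{Ne} J.~Neukirch, \emph{Kennzeichnung der $p$-adischen und
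der endlichen algebraischen Zahlk\"orper}, Invent. Math. \textbf{6}
(1969), 296--314.

\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg,
\emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[OAI]{OAI} OpenAI, \emph{Open homomorphisms of global solvably
closed Galois groups}, preprint, October 2026,
\url{https://github.com/openai/math}.

\bibitem[Sh]{Sh} R.~Shimizu, \emph{The pro-$p$ anabelian geometry of
number fields with a complex prime}, arXiv:2612.29355.

\bibitem[ST]{ST} M.~Sa\"\i di and A.~Tamagawa, \emph{The $m$-step
solvable anabelian geometry of number fields}, J. Reine Angew. Math.
\textbf{789} (2022), 153--186; arXiv:1909.08829.

\bibitem[U]{U} K.~Uchida, \emph{Isomorphisms of Galois groups},
J. Math. Soc. Japan \textbf{28} (1976), 617--620.

\bibitem[W]{W} M.~Waldschmidt, \emph{Transcendance et exponentielles en
plusieurs variables}, Invent. Math. \textbf{63} (1981), 97--127.

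\end{thebibliography}

\end{document}
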